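\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Every non-special trivariate polynomial expands beyond $n^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We improve the exponent in the Elekes--R\'onyai theorem for all polynomials in three or more variables. There is an absolute constant $c_0>0$ such that every $f\in\RR[x_1,\ldots,x_k]$, $k\ge3$, that depends on all its variables and has neither the additive nor the multiplicative special form takes $\Omega(n^{3/2+c_0})$ values on every $n\times\cdots\times n$ Cartesian product. The previous general exponent was $3/2$, due to Raz, Sharir and De Zeeuw and to Raz and Shem Tov.

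For $k=3$ we obtain explicit exponents outside one narrow class. Every polynomial with no continuous coordinatewise symmetry has exponent at least $11/7$. Under a further linear independence condition the exponent is at least $5/3-\eps$, a bound that Raz recently proved for one family.
\end{abstract}

\section{Introduction}
Let $f\in\RR[x_1,\ldots,x_k]$ and let $A_1,\ldots,A_k\subset\RR$ have $n$ elements each. The Elekes--R\'onyai problem asks for a lower bound on the size of the image $f(A_1,\ldots,A_k)$. We always assume that $f$ depends on each of its variables. We call $f$ \emph{special} if
$$
f=h(p_1(x_1)+\cdots+p_k(x_k))\qquad\text{or}\qquad f=h(p_1(x_1)\cdots p_k(x_k))
$$
for univariate real polynomials $h,p_1,\ldots,p_k$. Such a polynomial can have an image of size $O(n)$. For $k=2$, Elekes and R\'onyai~\cite{ER} showed that no other polynomial can. Raz, Sharir and Solymosi~\cite{RSS} obtained the bound $\Omega(n^{4/3})$ for non-special $f$, and Solymosi and Zahl~\cite{SolZ} raised it to $\Omega(n^{3/2})$ by introducing the \emph{proximity method}. For more variables, the best general result has been the following.

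\begin{thm}[{\bf Raz--Sharir--De Zeeuw~\cite{RSdZ}, Raz--Shem Tov~\cite{RST}}]\label{known}
If $k\ge3$ and $f$ is not special, then $|f(A_1,\ldots,A_k)|=\Omega(n^{3/2})$.
\end{thm}

The exponent cannot be replaced by $2-\eps$. Pohoata~\cite{Poh} disproved the near-quadratic bound in two variables, and Roche-Newton, Schildkraut and Warren~\cite{RSW} disproved it for $xy+z$.

Exponents above $3/2$ have been known only for restricted classes of polynomials or sets. Stevens and Warren~\cite{SW} reached $3/2+3/170-\eps$ for $xy+z$ on three equal sets, and the energy estimates of Rudnev and Shkredov~\cite{RuSh} give a small gain for this polynomial on unrelated sets. Das, Pohoata and Sheffer~\cite{DPS} treated certain bivariate polynomials on sets with small sumset. Jahn and Raz~\cite{JR} improved Theorem~\ref{known} for polynomials of rank at least three, which requires $k\ge4$. Finally, Raz~\cite{Raz} adapted proximity to three variables and obtained the exponent $5/3-\eps$ for
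\begin{equation}\label{razpoly}
(x-y)^2+(\varphi(x)-z)^2,\qquad \deg\varphi\ge3.
\end{equation}
She asked for which other polynomials the method gives this exponent.

Our first result improves Theorem~\ref{known} with no additional hypothesis.

\begin{thm}\label{main}
There is an absolute constant $c_0>0$ with the following property. Let $k\ge3$ and let $f\in\RR[x_1,\ldots,x_k]$ be non-special. Then for all $A_1,\ldots,A_k\subset\RR$ of size $n$,
$$
|f(A_1,\ldots,A_k)|=\Omega(n^{3/2+c_0}),
$$
where the implied constant depends only on $\deg f$ and $k$.
\end{thm}

For most trivariate polynomials we prove a much larger gain. It is governed by two features of $f\in\RR[x,y,z]$.

A \emph{symmetry} of $f$ is a triple of real rational functions $\xi(x),\eta(y),\zeta(z)$, not all zero, with
\begin{equation}\label{sym}
\xi(x)f_x+\eta(y)f_y+\zeta(z)f_z\equiv0.
\end{equation}
For example, any polynomial in $x-y$ and $x-z$ has the symmetry $(1,1,1)$.

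Call the variable $x$ \emph{active} if $f_y/f_z$ depends on $x$, and likewise for $y$ and $z$. Every non-special $f$ has an active variable (Lemma~\ref{active}). Let $L$ be an algebraic closure of $\CC(y,z)$. For active $x$, put
$$
s_x(f):=\min\ \dim_L\operatorname{span}\{1,G,G_y,G_z\},
$$
where the span is taken in $L[x]$, and the minimum is over all decompositions $f=h(G)$ with $h\in\CC[t]$ and $G\in L[x]$. If none of the polynomials $f-w$, $w\in\CC$, has a repeated factor, then $h$ must be linear and we may simply take $G=f$. Let $s(f)\in\{2,3,4\}$ be the maximum of these numbers over the active variables.

\begin{thm}\label{table}
Let $f\in\RR[x,y,z]$ be non-special. For every $\eps>0$ and all $A,B,C\subset\RR$ of size $n$, we have $|f(A,B,C)|=\Omega(n^{\chi-\eps})$, where $\chi$ is given by the table
$$
\begin{array}{l|ccc}
 & s(f)=2 & s(f)=3 & s(f)=4\\ \hline
f\text{ arbitrary} & - & 20/13 & 8/5\\
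f\text{ has no symmetry} & 11/7 & 19/12 & 5/3
\end{array}
$$
The implied constant depends only on $\deg f$ and $\eps$. If $f$ has no symmetry, then in all cases $|f(A,B,C)|=\Omega(n^{11/7})$.
\end{thm}

The following polynomials illustrate the six positions of the table:
$$
\begin{array}{ccc}
xy+z,\ \ x(y+z) & (x-y)^2+z & (x-y)^2+(x-z)^3\\
xy+yz+zx & x^2+xy+z & (x-y)^2+(\varphi(x)-z)^2 .
\end{array}
$$
In the last example it suffices that $\deg\varphi\ge2$. Indeed, the relevant span is that of $1,x,\varphi,x^2+\varphi^2$, so $s(f)=4$. Also, \eqref{sym} reads $(\xi-\eta)(x-y)+(\xi\varphi'-\zeta)(\varphi-z)=0$. The first summand must be independent of $y$, and it vanishes for $y=x$. So $\xi=\eta$ is a constant and $\xi\varphi'(x)=\zeta(z)$, which forces $\xi=\eta=\zeta=0$. Thus Theorem~\ref{table} contains the result of~\cite{Raz}, and it answers the question asked there with an explicit sufficient criterion.

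To prove Theorem~\ref{table} we follow~\cite{Raz} and count pairs of nearby grid points at which $f$ takes the same value. The main difficulty for general $f$ comes from degenerate pairs, for which incidence bounds fail. We show that no proper subvariety can carry many of the pairs unless $f$ has a symmetry, and that a symmetry can be overcome by passing to a coarser scale. It then suffices to understand the generic pair. For $s(f)\ge3$ we do this with L\"uroth's theorem, and for $s(f)=2$ with a curvature computation. Our treatment of repeated curves resembles that of~\cite{DPS}, where the exponent $20/13$ also arises.

The empty position in the table leads to a problem about lines. There we combine the affine energy method of~\cite{RuSh,PRRW} with the polynomial Freiman--Ruzsa theorem and with a path-counting argument for unit equations, used earlier by Roche-Newton and Zhelezov~\cite{RNZ}. This step is the only reason that $c_0$ is very small, and we have not tried to optimize it. We do not expect the exponents in the table to be sharp, and our arguments do not improve the bivariate bound of~\cite{SolZ}.

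\section{Preliminaries}
Throughout, $d:=\deg f$ and $n$ is large. Implied constants may depend on $d$, and on $\eps$ where it appears.

\subsection{Varieties and decompositions}
Varieties are complex unless stated otherwise. A variety is \emph{bounded} if it is defined by $O(1)$ polynomials of degree $O(1)$. The varieties we construct from $f$ (components, closures of images, fibers, and loci outside which a generic property holds) are bounded uniformly in the coefficients of $f$. This is the usual Noetherian induction on the space of polynomials of degree at most $d$. We often use the fact that a bounded variety of dimension $e$ contains $O(N^e)$ points of any Cartesian product of sets of size at most $N$.

We also need the polynomial form of L\"uroth's theorem. Let $F$ be a field of characteristic zero and let $\phi\in F[x]$ be non-constant. Every field between $F(\phi)$ and $F(x)$ has the form $F(g)$, where $\phi=h\circ g$ for polynomials $h,g$ with $g$ monic and $g(0)=0$. Comparing top coefficients shows that such a $g$ is determined by $\phi$ and $\deg g$, and that the coefficients of $g$ and $h$ lie in the field generated by those of $\phi$.

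\subsection{Incidences}
Besides the Szemer\'edi--Trotter theorem~\cite{SzT}, we use three incidence bounds.

\begin{thm}[{\bf Sharir--Zahl~\cite{ShZ}}]\label{SZ}
Let $\sigma\ge2$. Take $m$ points and $N$ distinct irreducible curves of degree $O(1)$ in $\RR^2$. Suppose that the coefficient vectors of the curves lie in a bounded projective real variety of dimension at most $\sigma$. Then for every $\eps>0$ the number of incidences is
$$
O\Big(m^{\frac{2\sigma}{5\sigma-4}}N^{\frac{5\sigma-6}{5\sigma-4}+\eps}+m^{2/3}N^{2/3}+m+N\Big).
$$
\end{thm}

\begin{thm}[{\bf Fox--Pach--Sheffer--Suk--Zahl~\cite{FPSSZ}}]\label{Zar}
Consider a bipartite graph whose sides are sets of at most $M$ points in $\RR^2$, and whose edges are given by a semi-algebraic relation of complexity $O(1)$. If it contains no $K_{r,r}$ for some $r=O(1)$, then it has $O(M^{4/3})$ edges.
\end{thm}

\begin{thm}[{\bf Rudnev~\cite{Rud}}]\label{Rudnev}
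Take $N$ points and $N$ planes in $\RR^3$, with at most $m$ of the points on any line. Then there are $O(N^{3/2}+mN)$ incidences.
\end{thm}

For $f\in\RR[x,y,z]$ define
$$
\theta_{yz}:=\frac{f_{yz}}{f_yf_z},
$$
and define $\theta_{xy}$ and $\theta_{xz}$ similarly. These functions are related to the derivative test of~\cite{ER} through the identity
\begin{equation}\label{test}
\partial_y\partial_z\log(f_y/f_z)=f_z\,\partial_y\theta_{yz}-f_y\,\partial_z\theta_{yz}.
\end{equation}
The next lemma holds equally for the other two pairs of variables.

\begin{lem}\label{slice}
Fix $a,a'\in\RR$, and let $\Pi_1,\Pi_2\subset\RR^2$ have at most $M$ points each. Join $(b,b')\in\Pi_1$ to $(c,c')\in\Pi_2$ if the points $P=(a,b,c)$ and $P'=(a',b',c')$ satisfy
$$
f(P)=f(P'),\qquad (f_yf_z)(P)\,(f_yf_z)(P')\ne0,\qquad \theta_{yz}(P)\ne\theta_{yz}(P').
$$
The resulting graph has $O(M^{4/3})$ edges.
\end{lem}
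\begin{proof}
Write $u=(y,y')$, $v=(z,z')$ and $\Phi(u,v)=f(a,y,z)-f(a',y',z')$. By Theorem~\ref{Zar}, it suffices to exclude a complete bipartite graph on $u_1,\ldots,u_r$ and $v_1,\ldots,v_r$, with $r=d^2+1$. Given such a graph, put
$$
X=\{u\in\CC^2\mid \Phi(u,v_j)=0\text{ for all }j\},\qquad Y=\{v\in\CC^2\mid\Phi(u,v)=0\text{ for all }u\in X\}.
$$
Both sets are defined by polynomials of degree at most $d$, so each has at most $d^2$ isolated points. Hence some $u_i$ lies on a curve in $X$, and some $v_j$ lies on a curve in $Y$.

Let $P,P'$ correspond to the edge $(u_i,v_j)$. The two curves are smooth at $u_i$ and $v_j$, with tangent vectors $(1/f_y(P),1/f_y(P'))$ and $(1/f_z(P),1/f_z(P'))$. Since $\Phi$ vanishes on their product, its mixed derivative along these vectors is zero. That derivative equals $\theta_{yz}(P)-\theta_{yz}(P')$, a contradiction.
\end{proof}

\subsection{Multiplicative groups}
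The following statement combines the Balog--Szemer\'edi--Gowers theorem (see~\cite{TV}) with the weak polynomial Freiman--Ruzsa theorem over the integers~\cite[Theorem~1.3]{GGMT}. The latter applies because a finite set of positive reals generates a free abelian group.

\begin{thm}\label{PFR}
Let $S\subset\RR_{>0}$ be finite and let $K\ge2$. Suppose that $\alpha_1\alpha_4=\alpha_2\alpha_3$ has at least $|S|^3/K$ solutions in $S$. Then some subgroup of $\RR_{>0}$ of rank $O(\log K)$ contains at least $K^{-O(1)}|S|$ elements of $S$. The constants are absolute.
\end{thm}

\begin{thm}[{\bf Evertse--Schlickewei--Schmidt~\cite{ESS}}]\label{unit}
Let $H\subset\RR^*$ be a group of rank $r$, and let $w\ne0$. The equation $g_1+g_2+g_3+g_4=w$ has at most $\exp(24^{12}(4r+1))$ solutions in $H^4$ in which no nonempty subsum vanishes.
\end{thm}

\subsection{Active variables and symmetries}
\begin{lem}\label{active}
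Let $k\ge3$ and let $f\in\RR[x_1,\ldots,x_k]$ be non-special, with partial derivatives $f_1,\ldots,f_k$. Then there are distinct $i,j,l$ such that $f_i/f_j$ depends on $x_l$.
\end{lem}
\begin{proof}
Suppose that each $f_i/f_j$ depends only on $x_i$ and $x_j$. For $i\ge2$, choose $l\notin\{1,i\}$ and fix $x_l$ in the identity $f_i/f_1=(f_i/f_l)(f_l/f_1)$. This gives $f_i/f_1=u_i(x_i)v_i(x_1)$. Since $f_i/f_j$ does not involve $x_1$ for $i,j\ge2$, the functions $v_i$ are proportional. After rescaling, $f_i/f_1=u_i(x_i)/u_1(x_1)$ for all $i$.

On a small real box, $f$ is therefore a function of $U_1(x_1)+\cdots+U_k(x_k)$, where $U_i'=u_i\neq0$. Choose $A_i$ so that the sets $U_i(A_i)$ are arithmetic progressions with a common difference. Then $|f(A_1,\ldots,A_k)|\le kn$, contrary to Theorem~\ref{known}.
\end{proof}

\begin{lem}\label{local}
If \eqref{sym} holds on an open subset of $\CC^3$ with holomorphic $\xi,\eta,\zeta$ that are not all zero, then $f$ has a symmetry.
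\end{lem}
\begin{proof}
Fixing generic values of two variables and solving \eqref{sym} shows that each of $\xi,\eta,\zeta$ is rational. Now take real or imaginary parts.
\end{proof}

\begin{lem}\label{affine}
Let $x$ be active, with $s_x(f)=2$.\\
(i) We have $f=h(\alpha p(x)+\beta)$, where $h,p\in\CC[t]$, $p$ is monic with $p(0)=0$, and $\alpha,\beta\in L$ are algebraically independent over $\CC$.\\
(ii) If $f$ has no symmetry, then $d\theta\wedge df\not\equiv0$ for at least one $\theta\in\{\theta_{xy},\theta_{xz}\}$.
\end{lem}
\begin{proof}
(i) Take $f=h(G)$ with $G_y,G_z\in\operatorname{span}\{1,G\}$. Write $G=\alpha p+\beta$, where $\alpha,\beta\in L$, and $p\in L[x]$ is monic with $p(0)=0$. Then $p_y\in\operatorname{span}\{1,p\}$. But $p_y$ has smaller degree than $p$ and no constant term, so $p_y=0$. Similarly $p_z=0$, so $p\in\CC[x]$. Since
$$
f_y/f_z=(\alpha_yp+\beta_y)/(\alpha_zp+\beta_z)
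$$
depends on $x$, the Jacobian of $(\alpha,\beta)$ is nonzero.

(ii) We work locally, with holomorphic branches of $\alpha$ and $\beta$. Suppose that $\theta_{xy}$ and $\theta_{xz}$ are both functions of $f$. Since
$$
\theta_{xy}=\frac1{h'(G)}\cdot\frac{G_{xy}}{G_xG_y}+\frac{h''(G)}{h'(G)^2},
$$
the quotient $G_{xy}/(G_xG_y)$ is a function of $G$. If $\alpha_y\not\equiv0$, its reciprocal is $G-(\beta-\alpha\beta_y/\alpha_y)$. The expression in parentheses is then a function of $G$ that does not involve $x$, so it is a constant $c_1$. This means that $(\beta-c_1)/\alpha$ is independent of $y$. Arguing in the same way for $z$, we get
$$
\big[\,\alpha_y=0\ \text{ or }\ \beta=c_1+\alpha v(z)\,\big]\qquad\text{and}\qquad\big[\,\alpha_z=0\ \text{ or }\ \beta=c_2+\alpha u(y)\,\big].
$$
We cannot have $\alpha_y=\alpha_z=0$. If $\alpha_y=0$ and $\beta=c_2+\alpha u(y)$, then $G=c_2+\alpha(z)(p(x)+u(y))$, and \eqref{sym} holds with $(1/p',-1/u',0)$. The case $\alpha_z=0$ is analogous.

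In the remaining case, $c_2-c_1=\alpha(v(z)-u(y))$. If $c_1=c_2$, then $u=v$ is constant, contrary to the independence of $\alpha$ and $\beta$. So
$$
G=c_1+(c_2-c_1)\frac{p(x)+v(z)}{v(z)-u(y)},
$$
and \eqref{sym} holds with $(1/p',-1/u',-1/v')$. Here $u'$ and $v'$ are nonzero because $f$ depends on $y$ and $z$. In every case Lemma~\ref{local} gives a symmetry.
\end{proof}

\section{Proof of Theorem~\ref{table}}
Let $D:=f(A,B,C)$, and name the variables so that $x$ is active and $s(f)=s_x(f)$.

Let $1\le\rho\le n$ be an integer, to be chosen later. Cut each of $A,B,C$ into $t=\lceil n/\rho\rceil$ blocks of at most $\rho$ consecutive elements. An ordered pair of elements of one block, possibly equal, is called \emph{close}. Each of the three sets has at most
$$
M:=n\rho
$$
close pairs. A \emph{box} is a product of three blocks. Write $P=(x,y,z)$ and $P'=(x',y',z')$, and set
\begin{align*}
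Z&:=\{(P,P')\in\CC^6\mid f(P)=f(P')\},\\
Q&:=\{(P,P')\in Z\mid P\text{ and }P'\text{ lie in a common box}\}.
\end{align*}

Every irreducible factor of $f(P)-f(P')$ involves all six variables. For instance, a factor not involving $x'$ would divide the leading coefficient in $x'$, and so would lie in $\CC[y',z']$. It would then also divide the leading coefficient in $x$, which lies in $\CC[y,z]$. Hence each component of $Z$ has dimension $5$ and projects dominantly to any five coordinates.

We begin with the lower bound on $|Q|$, which is a form of the one in~\cite{Raz}.

\begin{prop}\label{lower}
We have $|Q|=\Omega(n^4\rho^2/|D|)$.
\end{prop}
\begin{proof}
The boxes are separated by fewer than $3t$ planes. Removing these planes from a real level set of $f$ leaves $O(t^2)$ connected components~\cite[Theorem~A.2]{SolT}. So each level set meets $O(t^2)$ boxes. Thus the $n^3$ grid points fall into $O(|D|t^2)$ classes according to their box and their value of $f$. Apply the Cauchy--Schwarz inequality.
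\end{proof}

Next we bound the part of $Q$ that lies in an arbitrary subvariety of lower dimension.

\begin{prop}\label{except}
Let $W\subset Z$ be a bounded variety of dimension at most $4$.\\
(i) We have $|Q\cap W|=O(n^3\rho)$.\\
(ii) If $f$ has no symmetry and $\rho\le n^{1/3}$, then $|Q\cap W|=O(n^3)$.
\end{prop}
\begin{proof}
Given $P$, there are $O(\rho^2)$ choices for $P'$, since it lies on a given level surface and in a given box. So the pairs for which $P$ lies on a fixed bounded surface number $O(n^2\rho^2)$, and the same holds for $P'$. For $P$ outside a suitable bounded surface, the fiber of $W$ over $P$ has dimension at most $1$, and so contains $O(\rho)$ points of a box. This proves (i).

For (ii), note that $n^2\rho^2$, $M^2$ and $nM^{4/3}$ are all $O(n^3)$, and that a bounded variety of dimension at most $3$ contributes $O(n^3)$. We may therefore assume that $W$ is irreducible of dimension $4$, and that it projects dominantly to both $P$ and $P'$. We regard the six coordinates as elements of the function field $\CC(W)$.

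Suppose that two of the pairs $(x,x')$, $(y,y')$, $(z,z')$ together have transcendence degree $4$. Outside a subvariety of dimension $3$, these two pairs determine a point of $W$ up to $O(1)$ choices. So $|Q\cap W|=O(M^2+n^3)$. From now on, assume that any two of the pairs have transcendence degree at most $3$.

Let $\partial$ be a nonzero derivation of $\CC(W)$ vanishing on $\CC(x,y,z)$. Its kernel consists of the elements algebraic over $\CC(x,y,z)$. From $f(P')=f(P)$ we get
\begin{equation}\label{deriv}
f_x(P')\,\partial x'+f_y(P')\,\partial y'+f_z(P')\,\partial z'=0.
\end{equation}
The three coefficients are nonzero, so at least two of $\partial x',\partial y',\partial z'$ are nonzero. The roles of the variables in this proposition are interchangeable, so we may assume $\partial y'\ne0$ and $\partial z'\ne0$. Then $x,y,z,y'$ and $x,y,z,z'$ are both transcendence bases. By our assumption,
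\begin{equation}\label{alg}
z'\text{ is algebraic over }\CC(z,y,y'),\quad x'\text{ is algebraic over }\CC(x,y,y')\text{ and over }\CC(x,z,z').
\end{equation}

\smallskip\noindent\emph{Case 1: $\partial x'\ne0$.} We show that $f$ has a symmetry, so this case does not occur. Now $z'$ is also algebraic over $\CC(z,x,x')$. Work near a generic point of $W$, with first coordinates $(x_0,y_0,z_0)$, and use $(x,y,z,y')$ as local coordinates. There are holomorphic functions $\Phi_1,\Phi_2,\Psi_1,\Psi_2$ with
$$
x'=\Phi_1(x,y,y')=\Phi_2(x,z,z'),\qquad z'=\Psi_1(z,y,y')=\Psi_2(z,x,x').
$$
Put $\tau:=\Psi_1(z_0,y,y')$. Since $\partial z'\ne0$, we can solve this as $y'=T_2(\tau,y)$, and $(x,y,z,\tau)$ are local coordinates. As $x'$ does not depend on $z$, we may compute it at $z=z_0$, which gives $x'=\Phi_2(x,z_0,\tau)=:T_1(\tau,x)$. As $z'$ does not depend on $x$, we get $z'=\Psi_2(z,x_0,T_1(\tau,x_0))=:T_3(\tau,z)$. Hence
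$$
f\big(T_1(\tau,x),T_2(\tau,y),T_3(\tau,z)\big)=f(x,y,z).
$$
Differentiating in $x$, $y$ and $z$ shows that each $T_i(\tau,\cdot)$ is locally invertible. So for fixed $\tau$, the derivatives $\partial T_i/\partial\tau$ are functions of $x'$, $y'$ and $z'$, respectively, and they are not all zero. Differentiating in $\tau$ now gives a relation \eqref{sym} at $P'$. Apply Lemma~\ref{local}.

\smallskip\noindent\emph{Case 2: $\partial x'=0$.} Now $x'$ is algebraic over $\CC(x,y,z)$. Together with \eqref{alg}, this makes it algebraic over both $\CC(x,y)$ and $\CC(x,z)$, and hence over $\CC(x)$. So $(x,x')$ lies on a bounded curve and takes $O(n)$ values on $Q\cap W$. If $\theta_{yz}(P)\ne\theta_{yz}(P')$ in $\CC(W)$, then Lemma~\ref{slice} gives $|Q\cap W|=O(nM^{4/3}+n^3)$, as required.

Suppose instead that $\theta_{yz}(P)=\theta_{yz}(P')$. Applying $\partial$ and comparing with \eqref{deriv}, we see that the right-hand side of \eqref{test} vanishes identically. Moreover, $(f_y/f_z)(P')=-\partial z'/\partial y'$ lies in $\CC(y,y',z,z')$, by \eqref{alg}. The element $x'$ is transcendental over this field, because $x$ is. Hence $f_y/f_z$ does not depend on its first variable. By \eqref{test}, it is locally a product $u(y)v(z)$. Then \eqref{sym} holds with $(0,1/u,-v)$, contrary to Lemma~\ref{local}.
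\end{proof}

It remains to count the generic pairs. For small $\eps>0$, put
$$
R_2:=M^{7/3},\qquad R_3:=n^{2/11}M^{24/11+2\eps},\qquad R_4:=M^{9/4+2\eps}.
$$

\begin{prop}\label{upper}
Suppose that $s(f)\ge3$ or that $f$ has no symmetry. Then there is a bounded variety $W\subset Z$ of dimension at most $4$ such that $|Q\setminus W|=O(R_{s(f)})$.
\end{prop}
\begin{proof}
Suppose first that $s(f)=2$, and take $\theta$ from Lemma~\ref{affine}(ii), say $\theta=\theta_{xy}$. If $\theta(P)=\theta(P')$ held on a component of $Z$, then fixing $P$ would show that $\theta$ is constant along the level surface of $f$ through a generic point $P'$. This is excluded by the choice of $\theta$. So the points of $Z$ at which $f_xf_y$ vanishes at $P$ or $P'$, or at which $\theta(P)=\theta(P')$, lie in a bounded variety $W$ of dimension at most $4$. For each of the at most $M$ close pairs $(c,c')$, Lemma~\ref{slice} bounds the contribution to $Q\setminus W$ by $O(M^{4/3})$. This gives $O(R_2)$.

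Now let $s(f)\ge3$. For $\lambda=(y,z,y',z')$, let $\gamma_\lambda$ be the curve $f(x,y,z)=f(x',y',z')$ in the $(x,x')$-plane. At a point $(x,x',\lambda)\in Z$ with $f_x(P)f_x(P')\ne0$, both $Z$ and $\gamma_\lambda$ are smooth. So this point lies on only one component of $Z$, and $(x,x')$ lies on only one irreducible component $\kappa(x,x',\lambda)$ of $\gamma_\lambda$. Identifying a curve with its defining polynomial up to scalars, we view $\kappa$ as a constructible map to a projective space.

Fix a component $Z_0$ of $Z$. It has a dense open subset $U$, consisting of points as above, on which $\kappa$ is a morphism whose nonempty fibers have pure dimension $5-\sigma$, where $\sigma:=\dim\kappa(U)$. We let $W$ be the union of the sets $Z_0\setminus U$ over all components. The fiber over $\gamma\in\kappa(U)$ is a union of dense open subsets of curves $\gamma\times\{\lambda\}$. So the closure $\Lambda_\gamma$ of its projection to the $\lambda$-space has pure dimension $4-\sigma$, and $\gamma\times\Lambda_\gamma\subset Z$.

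We claim that
\begin{equation}\label{sigma}
\sigma\ge s_x(f).
\end{equation}
The properties just listed remain valid over $L$. Since $Z_0$ dominates the $\lambda$-space, for general $(y',z')\in\CC^2$ there is an $L$-point of $U$ with these coordinates whose coordinates $y,z$ are the indeterminates. Since $x$ is active, we may also assume that $f_y(\cdot,y',z')$ and $f_z(\cdot,y',z')$ are linearly independent.

Let $\gamma$ be the value of $\kappa$ at this point, and let $V\subset L^4$ be the tangent space of $\Lambda_\gamma$ at $\lambda$. Then $\dim V\ge4-\sigma$. As $\gamma\times\Lambda_\gamma\subset Z$, every $(u,v,u',v')\in V$ satisfies
\begin{equation}\label{tangent}
uf_y(x,y,z)+vf_z(x,y,z)=u'f_y(x',y',z')+v'f_z(x',y',z')
\end{equation}
in the function field $L(x,x')$ of $\gamma$. Both $x$ and $x'$ are non-constant on $\gamma$. In particular, $(u,v)$ determines $(u',v')$.

The field $L(x)\cap L(x')$ contains $f(x,y,z)=f(x',y',z')$, and the right-hand side is a polynomial in $x'$ with complex coefficients. By L\"uroth's theorem, this field equals $L(g(x'))$, where $f(x',y',z')=h(g(x'))$ and $h,g\in\CC[t]$. The element $g(x')$ lies in $L(x)$ and is integral over $L[x]$. So it equals some $G\in L[x]$, and $f=h(G)$.

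By \eqref{tangent}, $h'(G)(uG_y+vG_z)$ lies in $L(x)\cap L(x')=L(G)$. Hence $uG_y+vG_z\in L(G)\cap L[x]=L[G]$. Its degree in $x$ is at most that of $G$, so it lies in $\operatorname{span}\{1,G\}$. The pairs $(u,v)$ with this property form a space of dimension
$$
4-\dim\operatorname{span}\{1,G,G_y,G_z\}\le4-s_x(f).
$$
Thus $4-\sigma\le\dim V\le4-s_x(f)$, which proves \eqref{sigma}.

We now count $Q\cap U$. Let $\Pi$ be the set of close pairs of $A$, and let $\Gamma:=\kappa(Q\cap U)$. Each curve of $\Gamma$ is the unique component of a real curve through a real point, so it is defined over $\RR$. For $\gamma\in\Gamma$, let $\mu(\gamma)$ be the number of values of $\lambda$ that occur among the points of $Q\cap U$ mapped to $\gamma$. These values lie in $\Lambda_\gamma$, and each consists of two close pairs. Therefore
$$
\mu(\gamma)\le\mu_0=O(n^{4-\sigma}),\qquad\sum_{\gamma\in\Gamma}\mu(\gamma)\le dM^2 .
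$$
Put $\Gamma_j:=\{\gamma\mid\mu(\gamma)\ge j\}$, so that $\sum_j|\Gamma_j|\le dM^2$. Then $|Q\cap U|$ is at most the sum, over $j\le\mu_0$, of the number of incidences between $\Pi$ and $\Gamma_j$. By Theorem~\ref{SZ} and concavity,
$$
|Q\cap U|=O\Big(\mu_0^{\frac2{5\sigma-4}}M^{\frac{12\sigma-12}{5\sigma-4}+2\eps}+\mu_0^{1/3}M^2+\mu_0M+M^2\Big).
$$
Since $n\le M\le n^2$, this is $O(R_4)$ for $\sigma=4$ and $O(R_3)$ for $\sigma=3$, and also $R_4\le R_3$. By \eqref{sigma}, it is $O(R_{s(f)})$ in either case. Sum over the components of $Z$.
\end{proof}

We now combine the three propositions. Let $C_0$ be a sufficiently large constant.

For the first row of the table, take $\rho=\lceil C_0|D|/n\rceil$. We may assume that $\rho\le n$, since otherwise $|D|=\Omega(n^2)$. Proposition~\ref{lower} gives $|Q|=\Omega(C_0n^3\rho)$. By Proposition~\ref{except}(i), at most half of $Q$ lies in the variety $W$ of Proposition~\ref{upper}. Hence
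$$
n^2M=n^3\rho=O(R_{s(f)}).
$$
This gives $M=\Omega(n^{20/13-O(\eps)})$ for $s(f)=3$, and $M=\Omega(n^{8/5-O(\eps)})$ for $s(f)=4$. Since $M\le C_0|D|+n$, the first row follows.

For the second row, take $\rho=\lceil(C_0|D|/n)^{1/2}\rceil$. We may assume that $\rho\le n^{1/3}$, since otherwise $|D|=\Omega(n^{5/3})$. Now $|Q|=\Omega(C_0n^3)$, and Proposition~\ref{except}(ii) shows that at most half of $Q$ lies in $W$. Hence $n^3=O(R_{s(f)})$. For $s(f)=2,3,4$, this gives respectively
$$
M=\Omega(n^{9/7}),\qquad M=\Omega(n^{31/24-O(\eps)}),\qquad M=\Omega(n^{4/3-O(\eps)}).
$$
Since $M^2=O(n|D|+n^2)$, we obtain the exponents $11/7$, $19/12-O(\eps)$ and $5/3-O(\eps)$. Rescaling $\eps$ completes the proof of Theorem~\ref{table}.\hfill$\square$

\section{Proof of Theorem~\ref{main}}
The remaining case rests on the following statement about lines. The Szemer\'edi--Trotter theorem alone gives it with exponent $3/2$.

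\begin{prop}\label{lines}
There is an absolute constant $c_1>0$ with the following property. Let $X\subset\RR$ have $\Theta(n)$ elements, and let $\LL$ be a set of $\Theta(n^2)$ maps $\ell(x)=\alpha x+\beta$ with $\alpha>0$ and $\beta\in\RR$. Suppose that each line in the $(\alpha,\beta)$-plane contains $O(n)$ elements of $\LL$. Then
$$
Y:=\{\ell(x)\mid\ell\in\LL,\ x\in X\}
$$
has $\Omega(n^{3/2+c_1})$ elements.
\end{prop}
\begin{proof}
Put $K:=\max\{\log n,\,|Y|/n^{3/2}\}$. We will show that $K\ge n^{c_1}$, so we may assume $K\le n^{1/10}$. As $K\to\infty$, multiplicative constants can be absorbed into powers of $K$. All exponents written as $O(1)$ below are absolute.

\smallskip\noindent\emph{Step 1: many compositions coincide.} This step follows~\cite{RuSh}. For an affine map $g$, let $m(g)$ be the number of pairs $(\ell,\ell')\in\LL^2$ with $(\ell')^{-1}\circ\ell=g$, and let $i(g)$ be the number of $x\in X$ with $g(x)\in X$. The sum $\sum_gm(g)i(g)$ counts the solutions of $\ell(x)=\ell'(x')$. By Cauchy--Schwarz, it is $\Omega(n^{9/2}/K)$.

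The terms with $i(g)\le1$ contribute at most $\sum_gm(g)=O(n^4)$, which is negligible. By the Szemer\'edi--Trotter theorem, $\sum_{i(g)\ge2}i(g)^3=O(n^4\log n)$. H\"older's inequality in the form $(\sum mi)^3\le(\sum m)(\sum m^2)(\sum i^3)$ now gives
$$
E:=\sum_gm(g)^2=\Omega(n^{11/2}/K^4).
$$

\smallskip\noindent\emph{Step 2: the slopes have large multiplicative energy.} We use the decomposition of $E$ from~\cite{PRRW}. The quantity $E$ counts the quadruples of maps $\ell_j(x)=\alpha_jx+\beta_j$ in $\LL$ with
$$
\alpha_1\alpha_4=\alpha_2\alpha_3,\qquad(\beta_1-\beta_2)\alpha_4=(\beta_3-\beta_4)\alpha_2.
$$
Let $N_\lambda$ be the number of pairs in $\LL^2$ whose slopes have product $\lambda$. For fixed $\lambda=\alpha_1\alpha_4=\alpha_2\alpha_3$, the second equation says that the point $(u,v,w)=(\alpha_4,\beta_4,\beta_1\alpha_4)$ lies on the plane $w-\beta_2u+\alpha_2v=\beta_3\alpha_2$. There are $N_\lambda$ distinct points and $N_\lambda$ distinct planes.

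Every line contains $O(n)$ of the points. Indeed, on a line parallel to the $w$-axis, $\ell_4$ and the slope of $\ell_1$ are fixed. Any other line projects injectively to a line in the $(\alpha_4,\beta_4)$-plane. Since $\sum_\lambda N_\lambda=O(n^4)$, Theorem~\ref{Rudnev} gives $E=O(\sum_\lambda N_\lambda^{3/2}+n^5)$. The term $n^5$ is negligible, and Cauchy--Schwarz yields
$$
\sum_\lambda N_\lambda^2=\Omega(n^7/K^8).
$$

\smallskip\noindent\emph{Step 3: many slopes lie in a group of small rank.} Let $\nu(\alpha)$ be the number of maps of slope $\alpha$, so that $\nu(\alpha)=O(n)$. Then
$$
\sum_\lambda N_\lambda^2=\sum_{\alpha_1\alpha_4=\alpha_2\alpha_3}\nu(\alpha_1)\nu(\alpha_2)\nu(\alpha_3)\nu(\alpha_4).
$$
Let $S:=\{\alpha\mid\nu(\alpha)\ge n/K^9\}$, so that $|S|=O(nK^9)$. The terms with some $\alpha_j\notin S$ contribute $O(n^7/K^9)$. So $\alpha_1\alpha_4=\alpha_2\alpha_3$ has $\Omega(n^3/K^8)$ solutions in $S$, and in particular $|S|=\Omega(n/K^3)$. By Theorem~\ref{PFR}, a group of rank $O(\log K)$ contains $nK^{-O(1)}$ elements of $S$. Hence it contains the slopes of a set $\LL'\subset\LL$ of at least $n^2K^{-O(1)}$ maps.

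\smallskip\noindent\emph{Step 4: counting walks.} Fix $x_0<x_1$ in $X$, and let $H$ be generated by the group from Step~3 together with $-1$ and $x_1-x_0$. Form a graph on $Y$ by joining $\ell(x_0)$ to $\ell(x_1)$ for each $\ell\in\LL'$. Different maps give different edges, and adjacent vertices differ by an element of $H$. Pass to a subgraph of minimum degree
$$
\Delta\ge|\LL'|/|Y|\ge n^{1/2}K^{-O(1)}.
$$
If $\Delta\le14$, then $K\ge n^{c_1}$ and we are done.

Otherwise, fix a vertex and consider the walks of length four from it whose increments $g_1,\ldots,g_4$ have no vanishing nonempty subsum. At each step at most seven increments are forbidden, so there are at least $(\Delta/2)^4$ such walks. By Theorem~\ref{unit}, at most $K^{O(1)}$ of them end at any given vertex. Therefore
$$
n^2K^{-O(1)}\le(\Delta/2)^4\le|Y|K^{O(1)}\le n^{3/2}K^{O(1)},
$$
and again $K\ge n^{c_1}$.
\end{proof}

We can now prove Theorem~\ref{main}. By Lemma~\ref{active}, there are distinct $i,j,l$ with $f_{il}f_j-f_if_{jl}\not\equiv0$. For large $n$, we can substitute elements of the corresponding sets for all other variables so that this polynomial remains nonzero. The result is a trivariate polynomial with an active variable, and a special polynomial has no active variable. So it suffices to treat a non-special $f\in\RR[x,y,z]$. Let $D=f(A,B,C)$.

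If $s(f)\ge3$, then Theorem~\ref{table} gives $|D|=\Omega(n^{20/13-\eps})$. Otherwise, Lemma~\ref{affine}(i) gives, after renaming the variables,
$$
f=h(\alpha p(x)+\beta).
$$
Let $e=\deg h$, and let $h_e$ be the leading coefficient of $h$. By adding a constant to $\beta$, we may assume that $h$ has no term of degree $e-1$. Expanding $f$ in powers of $p$, we get $f=\sum_jF_j(y,z)p(x)^j$ with polynomials $F_j$, and
\begin{equation}\label{coeffs}
F_e=h_e\alpha^e,\qquad F_{e-1}=eh_e\alpha^{e-1}\beta.
\end{equation}
The normalized right factor $p$ of the real polynomial $f$ is determined by its degree, so it is real. Hence the $F_j$ are real too. Since $\alpha$ and $\beta$ are algebraically independent, the map $F=(F_e,F_{e-1})\colon\CC^2\to\CC^2$ is dominant.

Discard the $O(n)$ pairs $(b,c)\in B\times C$ at which $F_e$ or the Jacobian of $F$ vanishes. By \eqref{coeffs}, $\alpha$ and $\beta$ are integral over $\CC[y,z,1/F_e]$. So at each remaining pair they specialize to complex numbers $\alpha_{b,c}\ne0$ and $\beta_{b,c}$, which satisfy \eqref{coeffs} and
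$$
f(x,b,c)=h(\alpha_{b,c}\,p(x)+\beta_{b,c}).
$$
These two numbers determine $F(b,c)$, so each pair of values arises from $O(1)$ pairs $(b,c)$. Moreover, if $(\alpha_{b,c},\beta_{b,c})$ lies on a given line, then $F(b,c)$ lies on a bounded curve. Then so does $(b,c)$, and this leaves $O(n)$ possibilities.

By \eqref{coeffs}, the ratios $\beta_{b,c}/\alpha_{b,c}$ are real, and the numbers $\alpha_{b,c}$ lie on at most $2e$ rays from the origin. Keep the $\Omega(n^2)$ pairs that belong to the most popular ray $\omega\RR_{>0}$. The real maps
$$
x\mapsto(\alpha_{b,c}\,x+\beta_{b,c})/\omega
$$
and the set $X=p(A)$ satisfy the hypotheses of Proposition~\ref{lines}. The corresponding set $Y$ is contained in $\omega^{-1}h^{-1}(D)$, so $|Y|\le d|D|$. Hence $|D|=\Omega(n^{3/2+c_1})$.

Since $20/13>3/2+1/30$, Theorem~\ref{main} holds with $c_0=\min\{c_1,1/30\}$.\hfill$\square$

\end{document}
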